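# The approximability of the Gromov-Wasserstein distance between trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well the Gromov-Wasserstein distance of order one between trees can be approximated in polynomial time. For two tree metrics on $N$ equally weighted points, with arbitrary edge lengths, we give a deterministic algorithm that finds a coupling within a factor $2^{O(\sqrt{\log N})}$ of optimal. In fact, only one of the two spaces needs to be a tree. The factor is optimal up to the constant in the exponent, already for ultrametric spaces, unless NP has quasi-polynomial time algorithms. We also show that order one is exceptional. For every $1<p<\infty$, it is NP-hard to approximate the distance of order $p$ between ultrametric spaces within a fixed power of $N$.

## 1. Introduction

Dendrograms, phylogenies and other hierarchical summaries of data often have to be compared when no correspondence between their leaves is known. A common solution is to model them as metric measure spaces and to search for the soft correspondence that best preserves distances. Let $\mathcal X=(X,d_X,\mu_X)$ and $\mathcal Y=(Y,d_Y,\mu_Y)$ be finite metric measure spaces and let $1\le p<\infty$. A coupling $\mu$ of $\mu_X$ and $\mu_Y$ has distortion
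$$\operatorname{dis}_p(\mu)=\Big(\iint |d_X(x,x')-d_Y(y,y')|^p\,\mu(dx\times dy)\,\mu(dx'\times dy')\Big)^{1/p}.$$
The *Gromov-Wasserstein distance* of Mémoli [15] is $d_{\mathrm{GW},p}(\mathcal X,\mathcal Y)=\frac12\min_\mu \operatorname{dis}_p(\mu)$.

Computing this minimum is NP-hard [6, 22]. In practice it is estimated from above by local search [15, 20] and from below by invariants such as distance distributions. Neither estimate has a multiplicative guarantee, and the standard lower bounds can vanish for non-isomorphic spaces.

Mémoli, Munk, Wan and Weitkamp [16] proposed to restrict attention to structured spaces, such as trees and ultrametric spaces, in the hope that the structure makes computation easier. They obtained an exact algorithm for an ultrametric modification of the distance of order $\infty$. For finite orders they had to rely on local search and lower bounds.

This paper asks how much tree structure helps in computing $d_{\mathrm{GW},p}$ itself. The answer depends sharply on $p$.

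| Order | Ratio achieved for trees | Ratio excluded for ultrametrics |
|---|---|---|
| $p=1$ | $2^{C\sqrt{\log N}}$ | $2^{c\sqrt{\log N}}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^2n)})$ |
| $1<p<\infty$ | $N^{2(p-1)/p+o(1)}$ | $N^{c(p-1)/p^2}$, unless $\mathrm P=\mathrm{NP}$ |

Here $c,C>0$ are absolute constants, and both spaces carry the uniform measure on $N$ points.

### 1.1. The proposed approach

A good coupling between two trees need not respect their hierarchies. If a branch is separated from its neighbours by only a short edge, it can be matched at little cost to a branch in a quite different place. A dynamic program that matches children only to children of matched parents overlooks this.

We therefore allow the dynamic program to discard a subtree at the price of detaching it, and we match the discarded subtrees with each other afterwards. This second matching is expensive if the first one has used up the suitable partners. The cancellation property of the $1$-Wasserstein distance bounds the extra expense by the cost of the pairs already matched. The bound loses a constant factor each time it is used. By rounding masses and prices to powers of $\kappa\approx2^{\sqrt{\log N}}$, we arrange that only $O(\sqrt{\log N})$ such losses accumulate.

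Our hardness proof shows that these losses cannot be avoided. It builds a gadget that multiplies a given approximation gap by a constant, and nests the gadget inside itself.

### 1.2. Overview of our results

**Section 2.** We reduce the comparison of trees to a matching problem between ultrametrics with polynomially bounded integer values.

**Section 3.** We introduce an alignment problem for *ranked trees* and approximate it by a hierarchy of transport problems (Theorem 3.1). This is the core of the algorithm.

**Section 4.** We derive the $2^{O(\sqrt{\log N})}$-approximation of $d_{\mathrm{GW},1}$ (Theorem 4.2). We extend it to the comparison of a tree with an arbitrary metric space and, with a small additive error, to arbitrary measures.

**Section 5.** We prove the matching lower bound for $p=1$ (Theorem 5.3) and the polynomial lower bound for $p>1$ (Theorem 5.4).

The longer proofs are collected in the appendices.

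### 1.3. Related work

*Comparing trees: the optimal transport perspective.* The ultrametric distances of [16] and the flow-based discrepancies of Le, Ho and Yamada [11] exploit tree structure by changing the objective. We keep the original objective. Breitung, Gervens and Pörzgen [6] prove that $d_{\mathrm{GW},p}$ is NP-hard for graph metrics, and they rule out an approximation scheme for its analogue over bijections; see also Soh [22]. We know of no earlier subpolynomial approximation ratio for $d_{\mathrm{GW},1}$ on trees or ultrametric spaces, and of no earlier superconstant hardness on these classes.

*Comparing trees: the approximation algorithms perspective.* Dense quadratic assignment problems have additive approximation schemes, which run in quasi-polynomial time in general [5] and in polynomial time for bounded VC dimension [8]. Additive guarantees say little when the two spaces are close. Ultrametrics with a single nontrivial level correspond to the edit distance between cluster graphs, studied in [12]. For the Gromov-Hausdorff distance between trees, see the algorithms and hardness results in [1, 21].

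Several of our tools are standard. The passage from trees to ultrametrics follows [2], and concavity is used to obtain bijections as in [13]. We also use randomly shifted grids [3] and subtree comparison by bipartite matching [14]. Balancing a loss per scale against the number of scales is familiar from the work of Ostrovsky and Rabani on edit distance [18]. Our lower bounds start from hardness theorems for three-dimensional matching [10, 19] and for decoding [17].

## 2. Preliminaries

Logarithms are to base $2$ unless indicated otherwise. To approximate a quantity $d$ within a factor $\alpha$ means to output a number in $[d,\alpha d]$.

### 2.1. Uniform spaces and bijections

An *$N$-point space* is a set of $N$ elements with a rational pseudometric and the uniform measure. Since distance zero is allowed, this covers all measures whose masses are multiples of $1/N$. In particular, uniform spaces with $m$ and $n$ points can both be regarded as $mn$-point spaces.

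A *tree space* is one whose distances are the path lengths between some of the vertices of a tree with nonnegative edge lengths. Ultrametric spaces are tree spaces. We identify a bijection $f:X\to Y$ with the coupling that gives mass $1/N$ to each pair $(x,fx)$.

**Lemma 2.1.** *Let $|X|=|Y|=N$, let $g:X\times Y\to\mathbb R$, and let $1\le p<\infty$. Let $u_X$ and $u_Y$ be symmetric functions on $X^2$ and $Y^2$ that satisfy the strong triangle inequality but need not vanish on the diagonal. Then*
$$\iint|u_X(x,x')-u_Y(y,y')|^p\,d\mu\,d\mu+\int g\,d\mu$$
*attains its minimum over couplings of the uniform measures at a bijection.*

*Proof.* Let $t_0<\dots<t_m$ be the values of $u_X$ and $u_Y$, and put $c_{ij}=|t_i-t_j|^p$. Convexity of $|\cdot|^p$ gives $\gamma_{ij}:=c_{i+1,j}+c_{i,j+1}-c_{ij}-c_{i+1,j+1}\ge0$. By telescoping,
$$|u_X-u_Y|^p=|u_X-t_m|^p+|u_Y-t_m|^p-\sum_{i,j<m}\gamma_{ij}\,\mathbf 1[u_X\le t_i]\,\mathbf 1[u_Y\le t_j].$$
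The integrals of the first two terms depend only on the marginals.

The relations $u_X\le t_i$ and $u_Y\le t_j$ are equivalence relations on subsets of $X$ and $Y$. So the product of their indicators integrates to $\sum_{B,C}\mu(B\times C)^2$, where $B$ and $C$ range over the equivalence classes. Hence the objective is concave in $\mu$, and the Birkhoff-von Neumann theorem gives the claim. ∎

For $N$-point ultrametric spaces we therefore have
$$\Delta_p(X,Y):=\min_f\sum_{x,x'}|u_X(x,x')-u_Y(fx,fx')|^p=N^2\big(2d_{\mathrm{GW},p}(\mathcal X,\mathcal Y)\big)^p,\tag{1}$$
where $f$ ranges over bijections.

### 2.2. From trees to ultrametrics

A *rooted instance* consists of two $N$-element sets $X,Y$ with pseudo-ultrametrics $u_X,u_Y$ and nonnegative functions $r_X:X\to\mathbb R$, $r_Y:Y\to\mathbb R$. The task is to find a bijection minimizing
$$\operatorname{cost}(f)=\sum_{x,x'}|u_X(x,x')-u_Y(fx,fx')|+N\sum_x|r_X(x)-r_Y(fx)|.$$
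The instance is *bounded* if all four functions take values in $\{0,1,\dots,T\}$, where $T=4N^4$.

**Proposition 2.2.** *Suppose that bounded instances can be solved in polynomial time within a factor $\alpha<N/5$. Then, for $N$-point tree spaces, one can find in polynomial time a bijection $f$ with $\frac12\operatorname{dis}_1(f)\le50\alpha\, d_{\mathrm{GW},1}(\mathcal X,\mathcal Y)$.*

The proof is given in Appendix A.

## 3. Aligning ranked trees

### 3.1. Ranked trees

Fix integers $\kappa\ge2$ and $K,L\ge0$. A *ranked pair* consists of rooted trees $\mathcal T,\mathcal T'$ whose leaf sets $X,Y$ have equal size. We write $|v|$ for the number of leaves at or below a node $v$.

Every node has a colour. The colour determines a *rank* in $\{0,\dots,K\}$ and a *class* in $\{0,\dots,L+1\}$. The rank will measure the price of mismatching the node, and the class its approximate size. We require the following.

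- **(R1)** One colour is reserved for the leaves; it has rank $K$ and class $0$. Another is reserved for the roots; it has rank $K$ and is the only colour of class $L+1$.
- **(R2)** The class of a node is at most the class of its parent.
- **(R3)** Any two nodes $v,w$ of the same class, in either tree, satisfy $|v|\le\kappa|w|$.

An *alignment* $\sigma$ is a colour-preserving injection from a set of nodes of $\mathcal T$, containing the root and all leaves, to the nodes of $\mathcal T'$. It need not preserve ancestry.

The *$k$-chain* of a leaf is the sequence of nodes of rank at least $k$ on its path to the root. A leaf $x$ is *$k$-faithful* if $\sigma$ maps its $k$-chain term by term onto the $k$-chain of $\sigma x$. A $k$-faithful leaf is $j$-faithful for all $j\ge k$. Let $e_k(\sigma)$ be the number of leaves of $\mathcal T$ that are not $k$-faithful, and put
$$\operatorname{err}(\sigma)=\sum_{k=0}^K\kappa^ke_k(\sigma).$$

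**Theorem 3.1.** *There is a deterministic algorithm that minimizes $\operatorname{err}$ within the factor $2^{L+1}4^{K+1}\kappa$. Its running time is polynomial in the number of nodes, $K$, $L$ and $\log\kappa$.*

### 3.2. A transport distance between blocks

Let $\mathcal T_k$ be the tree on the nodes of rank at least $k$, in which the parent of a node is its nearest proper ancestor of rank at least $k$. Delete all edges of $\mathcal T_k$ that join different classes. The resulting components, other than the root, are the *$k$-blocks*. The same definitions apply to $\mathcal T'$.

A block $P$ is a rooted tree all of whose nodes have one class. Its size $|P|$ is the size of its top node, and its *anchor* is the parent of that node in $\mathcal T_k$. For $v$ of rank at least $k$, let $\partial_kv$ be the set of $k$-blocks anchored at $v$. Isomorphisms of blocks are required to preserve colours and top nodes. Condition (R2) has three consequences.

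- **(B1)** Distinct $k$-blocks of the same class have disjoint sets of leaves below them.
- **(B2)** For $j\ge k$, each $j$-block lies inside one $k$-block. An isomorphism of $k$-blocks restricts to isomorphisms between the $j$-blocks they contain.
- **(B3)** The blocks in $\partial_kv$ have smaller class than $v$.

We define a distance $\delta_k$ on the $k$-blocks of both trees and an extra symbol $\varnothing$, by induction on the class and for all $k$ at once. Put $\delta_k(P,\varnothing)=\kappa^k|P|$.

For sets $\mathcal A,\mathcal B$ of $k$-blocks, let $W_k(\mathcal A,\mathcal B)$ be the least cost of a partial matching between them. A matched pair costs $\delta_k(P,Q)$, and an unmatched block costs $\kappa^k|P|$.

For an isomorphism $\phi:P\to Q$ of $k$-blocks and $j\ge k$, put
$$n_j(\phi)=\sum_{v\in P,\ \operatorname{rank}(v)\ge j}W_j(\partial_jv,\partial_j\phi v),\qquad c_k(\phi)=\sum_{j=k}^K2^{j-k}n_j(\phi).$$
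By (B3) these expressions involve only blocks of smaller class. Finally, put
$$\delta_k(P,Q)=\min\Big(\kappa^k(|P|+|Q|),\ \min_{\phi:P\to Q}c_k(\phi)\Big),$$
where the inner minimum is infinite if there is no isomorphism. The weights $2^{j-k}$ will pay for the effect that a match at scale $k$ has on later choices at scale $j$.

An optimal matching for $W_k$ can always be chosen so that each matched pair comes with an isomorphism attaining $\delta_k$, since the other pairs can be left unmatched at the same cost. In particular, $W_k$ splits as a sum over classes.

**Lemma 3.2.** *Each $\delta_k$ is a pseudometric and can be computed in polynomial time, together with optimal isomorphisms. If $\mathcal A_0\subseteq\mathcal A$ and $\mathcal B_0\subseteq\mathcal B$, then*
$$W_k(\mathcal A\setminus\mathcal A_0,\mathcal B\setminus\mathcal B_0)\le W_k(\mathcal A,\mathcal B)+W_k(\mathcal A_0,\mathcal B_0).\tag{2}$$

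See Appendix B.1 for the proof.

### 3.3. The algorithm

A *$k$-map* is a colour-preserving isomorphism between subtrees of $\mathcal T_k$ and $\mathcal T'_k$ that contain the roots. We maintain a $k$-map $\sigma_k$ for each $k$. Initially it matches only the roots.

**Algorithm 1.** For $s=L,L-1,\dots,0$, and within each $s$ for $k=0,\dots,K$, do the following.

1. If $k\ge1$, take each isomorphism of $(k-1)$-blocks of class $s$ that has been added to $\sigma_{k-1}$. Add its restriction to the nodes of rank at least $k$ to $\sigma_k$. Call the resulting isomorphisms of $k$-blocks *inherited*.
2. For each $v\in\operatorname{dom}\sigma_k$ of class greater than $s$, consider the blocks of class $s$ in $\partial_kv$ and in $\partial_k\sigma_kv$ that were not matched in step 1. Compute an optimal $W_k$-matching between them and add its isomorphisms to $\sigma_k$. Call these *new*.

At the end, take the union of the $\sigma_k$ and match the remaining leaves arbitrarily.

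The quality of the output is measured against the number
$$\Psi=\sum_{k=0}^KW_k(\partial_ko,\partial_ko'),$$
where $o,o'$ are the two roots.

**Proposition 3.3.** *Algorithm 1 returns an alignment $\sigma$ with $\operatorname{err}(\sigma)\le\Psi$.*

**Proposition 3.4.** *Every alignment $\sigma$ satisfies $\Psi\le2^{L+1}4^{K+1}\kappa\operatorname{err}(\sigma)$.*

These statements are proved in Appendices B.2 and B.3. Together with Lemma 3.2 they give Theorem 3.1.

## 4. Approximating the Gromov-Wasserstein distance

### 4.1. Ultrametrics as ranked trees

Consider a bounded instance with $N\ge2$. Put
$$\kappa=2^{\lceil\sqrt{\log N}\rceil},\qquad L=\lfloor\log_\kappa N\rfloor+1,\qquad K=L+\lceil\log_\kappa T\rceil.$$
Then $K,L=O(\sqrt{\log N})$ and $NT<\kappa^K\le\kappa^2NT$.

Choose shifts $\theta\in[0,1)$ and $\zeta\in\{0,\dots,\kappa^K-1\}$. Give a set of $m$ points the class $s=\lfloor\theta+\log_\kappa m\rfloor$, so that $\kappa^{s-1}<m<\kappa^{s+1}$. Write $B_t(x)$ for the closed ball of radius $t$ around $x$. Besides its root and its leaf set $X$, the tree $\mathcal T$ has two kinds of nodes.

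- *Ball nodes.* For each integer $0\le t<T$ and each ball $B=B_t(x)$ there is a node $(B,t)$. Its parent is $(B_{t+1}(x),t+1)$, or the root if $t=T-1$. Its class $s$ is the class of $B$, and its colour is $(t,s)$. Its rank is the largest $k\in\{s,\dots,K\}$ such that $\kappa^{k-s}$ divides $t+\zeta$.
- *Markers.* The leaf $x$ is joined to $(B_0(x),0)$ through a path of $K+1$ nodes of class $0$, with ranks $0,\dots,K$ in this order. The marker of rank $k$ has colour $\big(k,\lfloor(Nr_X(x)+\zeta)/\kappa^k\rfloor\big)$.

Markers and ball nodes use separate sets of colours. We build $\mathcal T'$ from $Y$ with the same shifts. The result is a ranked pair of polynomial size.

**Proposition 4.1.**

1. *For all shifts and every alignment $\sigma$, the bijection $f=\sigma|_X$ satisfies $\operatorname{cost}(f)\le5(L+1)\kappa^2\operatorname{err}(\sigma)$.*
2. *For every bijection $f$ there are shifts and an alignment $\sigma$ with $\operatorname{err}(\sigma)\le2(K+1)\kappa\operatorname{cost}(f)$.*

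We prove this in Appendix C.1.

### 4.2. The approximation theorem

**Theorem 4.2.** *There are a constant $C$ and a deterministic polynomial time algorithm that, given two $N$-point tree spaces, returns a bijection $f$ with*
$$\tfrac12\operatorname{dis}_1(f)\le2^{C\sqrt{\log N}}\,d_{\mathrm{GW},1}(\mathcal X,\mathcal Y).$$

*Proof.* There are polynomially many choices of $\zeta$. The classes change only when $\kappa^\theta m$ is a power of $\kappa$ for some $m\le N$, so at most $N$ choices of $\theta$ need to be tried. Run Algorithm 1 for all these shifts and keep the cheapest bijection.

By Theorem 3.1 and Proposition 4.1, this solves bounded instances within the factor
$$\alpha=10(L+1)(K+1)\,2^{L+1}4^{K+1}\kappa^4=2^{O(\sqrt{\log N})}.$$
For large $N$ we have $\alpha<N/5$, and Proposition 2.2 applies. For the finitely many other values of $N$, we solve the rooted instances in Appendix A by enumeration. ∎

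The next corollary, proved in Appendix C.2, relaxes the assumptions.

**Corollary 4.3.** *Let $\mathcal X$ be a tree space, and let both $\mathcal X$ and $\mathcal Y$ have at most $n$ points.*

1. *If both measures are uniform and $Y$ is an **arbitrary** metric space, then $d_{\mathrm{GW},1}$ can be approximated within $2^{O(\sqrt{\log n})}$ in polynomial time.*
2. *Suppose that $Y$ is a tree space and the measures are arbitrary. For $0<\varepsilon<1$ one can find, in time polynomial in the input size and $1/\varepsilon$, a coupling $\mu$ with*
$$\tfrac12\operatorname{dis}_1(\mu)\le2^{O(\sqrt{\log(n/\varepsilon)})}d_{\mathrm{GW},1}(\mathcal X,\mathcal Y)+\varepsilon\max(\operatorname{diam}X,\operatorname{diam}Y).$$

**Remark 4.4 (Higher orders).** Every bijection satisfies $\operatorname{dis}_p(f)\le N^{2(p-1)/p}\operatorname{dis}_1(f)$, and $d_{\mathrm{GW},1}\le d_{\mathrm{GW},p}$. So the bijection of Theorem 4.2 approximates $d_{\mathrm{GW},p}$ within $N^{2(p-1)/p+o(1)}$.

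## 5. Hardness of approximation

### 5.1. Grouped transport

Both lower bounds pass through the following problem. A *grouped instance* consists of two finite sets $I,J$ of *items*. Each item has a colour and a position in $\{0,\dots,R\}$, where $R\ge2$. Each colour occurs equally often in $I$ and in $J$. Both sets are partitioned into *groups*, and the items of a group share one position.

For a colour-preserving bijection $g:I\to J$, let $\ell(a)$ be the distance between the positions of $a$ and $ga$. Put $\operatorname{len}_p(g)=\sum_a\ell(a)^p$. Let $\operatorname{br}(g)$ be the number of ordered pairs $(a,a')$ such that exactly one of the pairs $(a,a')$ and $(ga,ga')$ lies within a group.

**Lemma 5.1.** *From a grouped instance one can construct the following, in time polynomial in the input size and the number of points produced.*

1. *Given an integer $w\ge1$: ultrametric spaces with $2|I|$ points such that, for $1\le p<\infty$,*
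$$\Delta_p(X,Y)=\min_g\big(2\operatorname{len}_p(g)+4w^p\operatorname{br}(g)\big).$$
2. *Given $M$-point ultrametric spaces $X_0,Y_0$ and a rational $\omega>0$: ultrametric spaces with $RM|I|$ points such that*
$$\Delta_1(X,Y)=\min_g\big(\Delta_1(X_0,Y_0)\operatorname{len}_1(g)+\omega\operatorname{br}(g)\big).$$

The constructions are described in Appendix D.1.

### 5.2. The case $p=1$

We use Petrank's gap version of Kann's theorem on three-dimensional matching [10, 19]. There are constants $\varepsilon>0$ and $B$ for which the following problem is NP-hard. We are given a family $\mathcal S$ of at most $Bq$ triples in a set $V$ of $3q$ elements, and must distinguish two cases:

- *Yes:* $\mathcal S$ contains $q$ disjoint triples.
- *No:* $\mathcal S$ contains at most $(1-\varepsilon)q$ disjoint triples.

We may assume that $|\mathcal S|\ge q$ and that $\varepsilon<1$ is rational. Put $\gamma=1+\varepsilon/(18B)$.

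**Proposition 5.2.** *For every odd $R\ge3$ one can construct a grouped instance with $b=|I|$ items on each side, where $qR\le b\le3BqR$, such that:*

- *in the yes case, some $g$ has $\operatorname{len}_1(g)=b$ and $\operatorname{br}(g)=12q$;*
- *in the no case, every $g$ has $\operatorname{len}_1(g)+\operatorname{br}(g)\ge\gamma b$.*

The proof is in Appendix D.2. The important feature is that $\operatorname{br}$ does not grow with $R$ in the yes case. Almost all of the cost then comes from $\operatorname{len}_1$, and Lemma 5.1(2) multiplies this term by the distance between two spaces of our choice.

**Theorem 5.3.** *It is NP-hard to approximate $d_{\mathrm{GW},1}$ between $N$-point ultrametric spaces within any constant factor. Moreover, there is $c>0$ such that no polynomial time algorithm achieves the factor $2^{c\sqrt{\log N}}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^2n)})$.*

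*Proof.* Let $h\ge1$ and take the instance of Proposition 5.2 with $R=2^h+1$. Let $X_0,Y_0$ be two-point spaces with distances $1$ and $2$, and put $\omega_t=2(\gamma b)^t$. Obtain $X_{t+1},Y_{t+1}$ from $X_t,Y_t$ by Lemma 5.1(2) with $\omega=\omega_t$. Set $y_t=\Delta_1(X_t,Y_t)/\omega_t$. Then $y_0=1$ and
$$y_{t+1}=\frac1{\gamma b}\min_g\big(y_t\operatorname{len}_1(g)+\operatorname{br}(g)\big).$$

In the no case, induction gives $y_h\ge1$. In the yes case $y_{t+1}\le(y_t+12/R)/\gamma$, and therefore
$$y_h\le\gamma^{-h}+\frac{12}{(\gamma-1)R}=O(\gamma^{-h}).$$

By (1), the gap in $d_{\mathrm{GW},1}$ is $\Omega(\gamma^h)$. The spaces have $N=2(Rb)^h=2^{O(h^2+h\log q)}$ points, and their distances have bit length polynomial in $\log N$.

A large constant $h$ gives the first claim. For $h=\lceil\log q\rceil$ we have $N=2^{O(\log^2q)}$ and a gap of $2^{\Omega(\sqrt{\log N})}$, which gives the second. ∎

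### 5.3. The case $1<p<\infty$

Here we use the hardness of the binary nearest codeword problem [17, Chapter 7, Corollary 15], in its syndrome form; see also [9]. Given $A\in\mathbb F_2^{m\times n}$, $y\in\mathbb F_2^m$ and an integer $k\ge1$, it is NP-hard to distinguish two cases:

- *Yes:* $Az=y$ has a solution of Hamming weight at most $k$.
- *No:* every solution has weight greater than $Gk$, where $G=n^{1/200}$.

**Theorem 5.4.** *There is $c>0$ such that, for every fixed $1<p<\infty$, it is NP-hard to approximate $d_{\mathrm{GW},p}$ between $N$-point ultrametric spaces within the factor $N^{c(p-1)/p^2}$.*

We give the proof in Appendix D.3. Together with Remark 4.4, it shows that for $1<p\le2$ the best polynomial time ratio is $N^{\Theta(p-1)}$, unless $\mathrm P=\mathrm{NP}$.

## 6. Concluding remarks

For tree-shaped data, the choice of $p$ decides whether subpolynomial worst-case guarantees are possible. They are possible for $p=1$ and impossible for the widely used order $p=2$. Our algorithm has not been optimized, and its running time is a polynomial of high degree.

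Two questions remain open. The first is the optimal exponent for $p>1$. The second concerns masses with exponentially large denominators. We do not know whether the additive term in Corollary 4.3(2) can be removed while keeping a ratio that is subpolynomial in the number of points.

## Appendix A. Missing details from Section 2

*Proof of Proposition 2.2.* **Choosing roots.** Let $H$ bound both diameters. For base points $x_0\in X$ and $y_0\in Y$, put $r_X=d_X(x_0,\cdot)$ and
$$\tilde u_X(x,x')=H-\tfrac12\big(r_X(x)+r_X(x')-d_X(x,x')\big).$$
Define $r_Y$ and $\tilde u_Y$ in the same way. The subtracted term is the length of the common part of the paths from $x_0$ to $x$ and to $x'$. Hence $\tilde u_X$ is nonnegative and satisfies the strong triangle inequality. Setting the diagonals of $\tilde u_X,\tilde u_Y$ to zero gives pseudo-ultrametrics $u_X,u_Y$, and so a rooted instance.

For $x\ne x'$ we have $d_X(x,x')=2u_X(x,x')-2H+r_X(x)+r_X(x')$. It follows that every bijection satisfies
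$$N^2\operatorname{dis}_1(f)\le2\operatorname{cost}(f).$$

Conversely, let $\mu$ be an optimal coupling. Averaging over $(x_0,y_0)\sim\mu$ shows that some choice of base points satisfies $\int|r_X-r_Y|\,d\mu\le\operatorname{dis}_1(\mu)$. For this choice,
$$\iint|\tilde u_X-\tilde u_Y|\,d\mu\,d\mu+\int|r_X-r_Y|\,d\mu\le\tfrac52\operatorname{dis}_1(\mu).$$
By Lemma 2.1, some bijection satisfies the same bound. Dropping the diagonal terms gives $\min_f\operatorname{cost}(f)\le5N^2d_{\mathrm{GW},1}$. Since we can try all base points, it remains to solve rooted instances within the factor $10\alpha$.

**Bounding the values.** Scale the instance so that all values are integers, and let $\mathrm{OPT}$ be its optimal cost. Let $D$ be a power of two and put $\eta=D/N^2$.

First replace every value $a$ by $\lfloor a/\eta\rfloor$. The cost of each bijection then differs from $\operatorname{cost}(f)/\eta$ by at most $2N^2$. Next, sort the at most $4N$ distinct values and shorten every gap between consecutive values that exceeds $N^3$ to $N^3$. Both operations are monotone and fix $0$, so we obtain a bounded instance.

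If $\mathrm{OPT}\le D$, the bounded instance has optimum at most $3N^2$. The assumed algorithm returns a bijection $f$ of cost at most $3\alpha N^2<N^3$ in that instance. No term of this cost can span a shortened gap, so the second operation did not change the cost of $f$. Hence the original cost of $f$ is at most $\eta(3\alpha N^2+2N^2)\le5\alpha D$.

Try all powers of two from below $1/N$ up to a trivial upper bound on the cost. If $\mathrm{OPT}\ge1$, one of them lies in $[\mathrm{OPT},2\,\mathrm{OPT}]$. If $\mathrm{OPT}=0$, the smallest one gives cost less than $1$, hence cost $0$. ∎

## Appendix B. Missing details from Section 3

### B.1. Proof of Lemma 3.2

We argue by induction on the class. Suppose that every $\delta_j$ is a pseudometric on $\varnothing$ and the blocks of class less than $s$. For sets of such blocks, $W_j$ is an assignment problem once both sides are padded with copies of $\varnothing$. Kantorovich-Rubinstein duality gives
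$$W_j(\mathcal A,\mathcal B)=\max_F\Big(\sum_{P\in\mathcal A}F(P)-\sum_{Q\in\mathcal B}F(Q)\Big),$$
where $F$ ranges over the $1$-Lipschitz functions with $F(\varnothing)=0$.

This formula implies (2) and the triangle inequality for $W_j$. Taking $F=\pm\delta_j(\cdot,\varnothing)$ shows that $W_j(\mathcal A,\mathcal B)$ is at least $\kappa^j$ times the difference between the total sizes of $\mathcal A$ and $\mathcal B$.

Now consider $k$-blocks of class $s$. Isomorphisms can be inverted and composed, so $\min_\phi c_k(\phi)$ is a pseudometric, possibly with infinite values. The size $|P|$ equals the number of leaves of the original tree that belong to $P$, plus the total size of the $k$-blocks anchored in $P$. Isomorphisms preserve the first summand. Hence
$$c_k(\phi)\ge n_k(\phi)\ge\kappa^k\big||P|-|Q|\big|.$$
So $\delta_k$ is the shortest path pseudometric obtained by joining each $P$ to $\varnothing$ with an edge of length $\kappa^k|P|$. This completes the induction.

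Finally, $c_k(\phi)$ is a sum of terms that each depend on one pair $(v,\phi v)$. The cheapest isomorphism between the subtrees of two blocks below equally coloured nodes $v,w$ costs the term for $(v,w)$ plus a minimum cost perfect matching of their children in the blocks. Computing these values from the bottom up takes polynomial time. ∎

### B.2. Proof of Proposition 3.3

**The output is an alignment.** We show by induction that each $\sigma_k$ is a $k$-map and extends the restriction of $\sigma_{k-1}$ to the nodes of rank at least $k$. Only the anchors of inherited blocks need to be checked.

Let $P'$ be a $k$-block inside a $(k-1)$-block $P$ that has been matched to $Q$. Its anchor is the first node of rank at least $k$ on the path from the anchor of $P$ to the root. The map $\sigma_{k-1}$ sends this path to the corresponding path for $Q$. By the induction hypothesis, $\sigma_k$ therefore matches the anchor of $P'$ with the anchor of its image.

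At a node $v$ of rank $\rho$, all defined values $\sigma_k(v)$ equal $\sigma_\rho(v)$. So the union of the $\sigma_k$ is a well-defined injection. Every leaf in $\operatorname{dom}\sigma_k$ is $k$-faithful.

**A potential.** Consider the moment when exactly the classes greater than $s$ have been processed, where $-1\le s\le L$. Call a $k$-block of class greater than $s$ *abandoned* if its anchor is matched by $\sigma_k$ but the block itself is not. Write $\partial_k^{\le s}v$ and $\partial_k^{s}v$ for the blocks in $\partial_kv$ of class at most $s$ and exactly $s$. Put
$$\Psi_s=\sum_k\Big(\sum_{v\in\operatorname{dom}\sigma_k}W_k(\partial_k^{\le s}v,\partial_k^{\le s}\sigma_kv)+\kappa^k\sum_{\text{abandoned }k\text{-blocks }P}|P|\Big).$$
Then $\Psi_L=\Psi$. At the end, every leaf outside $\operatorname{dom}\sigma_k$ lies in or below an abandoned $k$-block. Hence $\operatorname{err}(\sigma)\le\Psi_{-1}$, and it suffices to prove $\Psi_{s-1}\le\Psi_s$.

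For the processing of class $s$, define:

- $A_k=\sum_vW_k(\partial_k^sv,\partial_k^s\sigma_kv)$, summed over $v\in\operatorname{dom}\sigma_k$ of class greater than $s$;
- $U_k$, which is $\kappa^k$ times the total size of the blocks left unmatched in step 2 at scale $k$;
- $n_{ij}=\sum n_j(\phi)$ for $i\le j$, summed over the isomorphisms $\phi$ that are new at scale $i$.

Every node of class $s$ added to $\sigma_j$ comes from exactly one isomorphism that is new at a scale $i\le j$. Since $W_k$ splits over classes,
$$\Psi_{s-1}-\Psi_s=\sum_kU_k+\sum_{i\le j}n_{ij}-\sum_kA_k.\tag{3}$$

The matchings in step 2 at scale $k$ have total cost $U_k+\sum_{j\ge k}2^{j-k}n_{kj}$. The inherited isomorphisms at scale $k$ have total $c_k$-cost $\sum_{i<k}\sum_{j\ge k}2^{j-k}n_{ij}$. Applying (2) at each anchor gives
$$U_k+\sum_{j\ge k}2^{j-k}n_{kj}\le A_k+\sum_{i<k}\sum_{j\ge k}2^{j-k}n_{ij}.$$
Sum this over $k$. The coefficient of $n_{ij}$ is $2^{j-i}$ on the left and $\sum_{k=i+1}^j2^{j-k}=2^{j-i}-1$ on the right. So the right-hand side of (3) is at most $0$. ∎

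### B.3. Proof of Proposition 3.4

Fix $\sigma$ and write $e_k=e_k(\sigma)$. Let $\mathcal D_k$ consist of the root and the $k$-chains of all $k$-faithful leaves. Then $\sigma|_{\mathcal D_k}$ is a $k$-map; call its image $\mathcal D'_k$. For $j\ge k$, the nodes of $\mathcal D_k$ of rank at least $j$ belong to $\mathcal D_j$.

Call a leaf *$k$-bad* if it is neither $k$-faithful nor the image of a $k$-faithful leaf. Each tree has $e_k$ such leaves. A node of $\mathcal T_k$ or $\mathcal T'_k$ outside $\mathcal D_k\cup\mathcal D'_k$ has only $k$-bad leaves below it.

Fix $0\le s\le L$. A pair $(P,Q)$ of $k$-blocks of class $s$ is *intact* if $P\subseteq\mathcal D_k$ and $\sigma(P)=Q$. In that case $\sigma|_P$ is an isomorphism, and $\sigma$ matches the two anchors.

*Claim: the $k$-blocks of class $s$ that are in no intact pair have total size at most $4\kappa e_k$.*

Let $P$ be such a block of $\mathcal T_k$. There are two possibilities.

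- The block $P$ contains a node $w\notin\mathcal D_k$.
- We have $P\subseteq\mathcal D_k$. Then $\sigma$ maps the top of $P$ to the top of a block $Q$, and $\sigma(P)\subsetneq Q$. The block $Q$ contains a node $w\notin\mathcal D'_k$, since otherwise $\sigma^{-1}(Q)$ would be a connected set of class $s$ strictly containing $P$.

In both cases $|P|\le\kappa|w|$ by (R3), and all leaves below $w$ are $k$-bad. Within each case, distinct blocks $P$ give nodes $w$ in distinct blocks. By (B1), each case contributes total size at most $\kappa e_k$. The same argument applies to $\mathcal T'_k$, which proves the claim.

Now put
$$G_k(s)=\sum_{\substack{v\in\mathcal D_k\\ \operatorname{class}(v)>s}}W_k(\partial_k^{\le s}v,\partial_k^{\le s}\sigma v),\qquad S_k=\sum_{\substack{v\in\mathcal D_k\\ \operatorname{class}(v)=s}}W_k(\partial_kv,\partial_k\sigma v).$$
Then $G_k(-1)=0$, $\sum_kG_k(L)=\Psi$ and $S_k\le G_k(s-1)$.

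The blocks of class less than $s$ contribute exactly $G_k(s-1)-S_k$ to $G_k(s)$. To bound the contribution of class $s$, match the intact pairs and leave all other blocks unmatched. By the claim, this costs at most $\sum_{j\ge k}2^{j-k}S_j+4\kappa^{k+1}e_k$. Therefore
$$G_k(s)\le\sum_{j\ge k}2^{j-k}G_j(s-1)+4\kappa^{k+1}e_k.$$

Let $G(s)=\sum_k4^kG_k(s)$. Since $\sum_{k\le j}4^k2^{j-k}\le2\cdot4^j$, we obtain
$$G(s)\le2G(s-1)+4^{K+1}\kappa\operatorname{err}(\sigma).$$
Iterating gives $\Psi\le G(L)\le2^{L+1}4^{K+1}\kappa\operatorname{err}(\sigma)$. ∎

## Appendix C. Missing details from Section 4

### C.1. Proof of Proposition 4.1

**Part 1.** Let $k(x)$ be the least $k$ for which $x$ is $k$-faithful, or $K+1$ if there is none. If $k(x)\ge1$, then $x$ is counted in $e_{k(x)-1}$. Hence
$$\sum_{x:\,k(x)\ge1}\kappa^{k(x)}\le\kappa\operatorname{err}(\sigma).\tag{4}$$

We have $N|r_X(x)-r_Y(fx)|<\kappa^{k(x)}$. For $k(x)\le K$ this holds because the markers of rank $k(x)$ have equal colours, and otherwise because $NT<\kappa^K$. The left side is an integer, so it vanishes when $k(x)=0$. By (4), the second term of $\operatorname{cost}(f)$ is at most $\kappa\operatorname{err}(\sigma)$.

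Next, consider $x,x'$ with $a=u_X(x,x')<b=u_Y(fx,fx')$ and $k:=k(x)\ge k(x')$. Let $s$ be the class of $B_a(x)$. We claim that
$$b-a<\kappa^{k-s}.$$
For $k=K+1$ this follows from $T\le\kappa^{K-L}$. For $k\le K$, suppose that it fails. Then some integer $t\in[a,b)$ satisfies $\kappa^{\max(k-s,0)}\mid t+\zeta$. The node $(B_t(x),t)$ has class at least $s$, hence rank at least $k$. It lies on the $k$-chains of both $x$ and $x'$, which are $k$-faithful. Its image is therefore a ball of radius $t<b$ containing $fx$ and $fx'$, a contradiction.

The claim forces $k\ge1$. For fixed $x$ and $s$, all the points $x'$ in question lie in one ball of class $s$, so there are fewer than $\kappa^{s+1}$ of them. Summing over $s$, the pairs belonging to $x$ contribute at most $(L+1)\kappa^{k(x)+1}$.

We lose a factor $2$ for the order of $x,x'$, and another for the case $a>b$, which is symmetric under replacing $\sigma$ by $\sigma^{-1}$. By (4), the first term of $\operatorname{cost}(f)$ is at most $4(L+1)\kappa^2\operatorname{err}(\sigma)$. This proves Part 1.

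**Part 2.** Choose $\theta$ and $\zeta$ independently and uniformly. Define $\sigma$ as follows.

- Match the roots, and match the leaves by $f$.
- Match a marker of $x$ to the corresponding marker of $fx$ whenever their colours agree.
- Match $(B,t)$ to $(C,t)$ whenever they have the same class and $|f(B)\cap C|>\frac12\max(|B|,|C|)$.

The majority condition makes $\sigma$ well defined and injective.

For $x\in X$ and $0\le t<T$, let $B=B_t(x)$, $C=B_t(fx)$ and $m=\max(|B|,|C|)$. Put $\xi(x,t)=|f(B)\,\triangle\,C|$. Then
$$\sum_{x,t}\xi(x,t)=\sum_{x,x'}|u_X(x,x')-u_Y(fx,fx')|.$$

The event that $(B,t)$ is not matched to $(C,t)$ depends only on $\theta$. We claim that its probability is at most $2\xi/m$, where $\xi=\xi(x,t)$. This is trivial if $\xi\ge m/2$. Otherwise $|f(B)\cap C|\ge m-\xi>m/2$, and the classes differ with probability at most
$$\log_\kappa\frac m{m-\xi}\le-\log_2(1-\xi/m)\le\frac{2\xi}m.$$

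Given $\theta$, let $s$ be the class of the larger ball. The probability that at least one of the two nodes has rank at least $k$ is at most $\kappa^{s-k}\le\kappa^{1-k}m$.

The markers of rank $k$ of $x$ and $fx$ have different colours with probability at most $N|r_X(x)-r_Y(fx)|\kappa^{-k}$. If they agree, so do all markers of higher rank.

The leaf $x$ is $k$-faithful unless these markers differ, or for some $t$ the two ball nodes are not matched to each other and one of them has rank at least $k$. A union bound gives
$$\mathbb E\,e_k(\sigma)\le2\kappa^{1-k}\operatorname{cost}(f).$$
Multiplying by $\kappa^k$ and summing over $k$ proves Part 2. ∎

### C.2. Proof of Corollary 4.3

**Part 1.** We use [7, Theorem 1]: given positive distances on a finite set, one can find in deterministic polynomial time a tree metric whose total absolute error is within a constant factor of the minimum.

Let $\mu$ be an optimal coupling. For each $y$, independently draw $h(y)\in X$ from $\mu$ conditioned on $y$. The tree pseudometric $d_X(h(y),h(y'))$ has expected $L^1(\mu_Y\otimes\mu_Y)$ distance at most $\operatorname{dis}_1(\mu)$ from $d_Y$. Tree pseudometrics are limits of tree metrics. So [7] finds a tree metric $d'$ on $Y$ with $\|d'-d_Y\|_{L^1}=O(d_{\mathrm{GW},1}(\mathcal X,\mathcal Y))$.

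Replacing $d_Y$ by $d'$ changes the distortion of every coupling by at most $\|d'-d_Y\|_{L^1}$. Now apply Theorem 4.2 with $N=|X||Y|$.

**Part 2.** Let $D$ be the larger diameter. Round both measures to multiples of $1/N$, changing each by at most $n/N$ in total variation. Gluing with maximal couplings converts couplings of the original measures into couplings of the rounded ones, and conversely. Each conversion changes $\operatorname{dis}_1$ by at most $4nD/N$.

Choose $N=O(n^2/\varepsilon^2)$ so that $N\ge64n^2/\varepsilon^2$ and the ratio in Theorem 4.2 is at most $\sqrt N$. The total additive error is then at most $8nD/\sqrt N\le\varepsilon D$. ∎

## Appendix D. Missing details from Section 5

Fix a colour-preserving bijection $g$ of a grouped instance. Call an item $a\in I$ *broken* if $g$ does not map the group of $a$ onto the group of $ga$. Each broken item is the first entry of a pair counted by $\operatorname{br}(g)$. So there are at most $\operatorname{br}(g)$ broken items.

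For $0\le i<R$, say that $a$ *crosses $i$* if exactly one of $a$ and $ga$ has position at most $i$. The crossing is *upward* if that one is $a$. The item $a$ crosses exactly $\ell(a)$ values of $i$. Counting gives the following conservation law.

> **(C)** For each colour, the number of upward crossings of $i$ minus the number of downward crossings equals the number of items of that colour at positions $\le i$ in $I$, minus the corresponding number in $J$.

### D.1. Proof of Lemma 5.1

Number the colours $1,\dots,m$, and let $H$ be a large integer. Replace each item of colour $c$ and position $i$ by a *cluster*.

- In Part 1, the cluster consists of two points at distance $cH+i$.
- In Part 2, it consists of $i$ copies of $Y_0$ and $R-i$ copies of $X_0$, with different copies at distance $cH$. In this part we put $w=\omega/(RM)^2$.

Distinct clusters are at distance $(m+1)H$ if their items lie in one group, and at distance $(m+1)H+w$ otherwise. Applying this to $I$ and $J$ gives $X$ and $Y$. Let $N$ be their common size.

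Let $E$ be the largest of $R$, $w$ and, in Part 2, the diameters of $X_0$ and $Y_0$. Take $H=\lceil(N^2+2)E\rceil$. Then $X$ and $Y$ are ultrametric, and every distance has the form $\lambda H+\epsilon$ with an integer *level* $\lambda$ and $0\le\epsilon\le E$.

Bijections preserving all levels exist, and they cost at most $N^2E^p$ in (1). Every other bijection costs at least $(H-E)^p>N^2E^p$. So an optimal bijection preserves levels. It maps clusters onto clusters of the same colour and, in Part 2, copies onto copies. In particular it induces a colour-preserving bijection $g:I\to J$.

Pairs of points in different clusters contribute $4w^p\operatorname{br}(g)$ in Part 1 and $\omega\operatorname{br}(g)$ in Part 2. In Part 1, the cluster of $a$ contributes $2\ell(a)^p$. In Part 2, at least $\ell(a)$ of its copies must be matched with a copy of the other space, and all remaining copies can be matched isometrically. Its least possible contribution is therefore $\ell(a)\Delta_1(X_0,Y_0)$. Every $g$ arises in this way, which proves both formulas. ∎

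### D.2. Proof of Proposition 5.2

The colours are the elements of $V$. For each $\tau\in\mathcal S$ and $1\le i\le R-1$, create a group $(\tau,i)$ at position $i$, with one item of each colour in $\tau$. Put it in $I$ if $i$ is even and in $J$ if $i$ is odd. For each colour, add a singleton group at position $0$ to $I$ and one at position $R$ to $J$. Then
$$b=3q+\tfrac32|\mathcal S|(R-1),\qquad qR\le b\le3Bq(R-1).$$

**Yes case.** For a triple $\tau$ outside the perfect matching, send $(\tau,i)$ to $(\tau,i-1)$ for all even $i$. For a triple in the matching, send its three singletons at position $0$ to $(\tau,1)$. Send $(\tau,i)$ to $(\tau,i+1)$ for even $i<R-1$, and send $(\tau,R-1)$ to the singletons at position $R$.

Every item moves by one. Each triple of the matching contributes six ordered pairs to $\operatorname{br}$ at each end.

**No case.** Every $\ell(a)$ is odd. Call $a$ *long* if $\ell(a)\ge3$, and *short* otherwise. For $i\in\{0,2,\dots,R-3\}$, let $\lambda_i$ be the number of long items crossing $i$. Let $\beta_i$ be the number of groups $(\tau,i+1)$ that are not the image of a group of $I$.

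A long item crosses at most $(\ell(a)+1)/2\le\ell(a)-1$ even values. The preimages of the items in a group counted by $\beta_i$ are broken. Hence
$$\sum_i\lambda_i\le\operatorname{len}_1(g)-b,\qquad\sum_i\beta_i\le\operatorname{br}(g).\tag{5}$$

Fix $i$. A short item crossing $i$ moves upward from $i$ to $i+1$. By (C), the net number of crossings is $1$ for each colour. Call a colour *clean* if none of its long items crosses $i$. A clean colour has exactly one short crossing. A colour with $\lambda\ge1$ long crossings has at most $1+\lambda\le2\lambda$ short ones.

Let $\mathcal M$ be the set of triples $\tau$ such that $(\tau,i+1)$ is the image of a group at position $i$. The crossing item of a clean colour lands in a group $(\tau,i+1)$. Either this group is counted by $\beta_i$, or $\tau\in\mathcal M$. So $\mathcal M$ covers at least $3q-\lambda_i-3\beta_i$ colours, and $|\mathcal M|\ge q-\lambda_i-\beta_i$.

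Each triple in $\mathcal M$ accounts for a separate short crossing in each of its colours. Hence at most $2\lambda_i$ of these triples contain a colour that is not clean, and the others are pairwise disjoint. This gives $q-3\lambda_i-\beta_i\le(1-\varepsilon)q$.

Summing over the $(R-1)/2$ values of $i$ and using (5), we obtain
$$\operatorname{len}_1(g)+\operatorname{br}(g)\ge b+\tfrac16\varepsilon q(R-1)\ge\gamma b.\qquad∎$$

### D.3. Proof of Theorem 5.4

After row reduction we may assume $1\le m\le n$. We may also assume that $k\le n$ and that $n$ is large in terms of $p$. Put $M=2m$. The colours are the rows of $A$ and one extra colour $*$. We form the following multisets of colours, called *bundles*:

- for each column, the rows in its support together with $M$ copies of $*$;
- $k$ bundles consisting of $M$ copies of $*$;
- for each row $v$, $k$ bundles consisting of two copies of $v$.

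Let $b_*=Mk$. For each row $v$, choose $b_v\in\{k,k+1\}$ with $b_v\equiv y_v\pmod 2$. Then $\|b\|_1\le2Mk$.

Choose integers $w$ and $R$ with
$$w^{p-1}\ge n^4\ge MGk,\qquad R\ge8Mkw^p,\qquad R=n^{O(p/(p-1))}.$$
Rounded powers of $n$ with fixed rational exponents will do.

For each bundle and each position $1,\dots,R-1$, put a group with those colours in both $I$ and $J$. For each colour $v$, including $*$, add $b_v$ singletons at position $0$ to $I$ and $b_v$ singletons at position $R$ to $J$. Apply Lemma 5.1(1). The resulting spaces have $N=n^{O(p/(p-1))}$ points.

**Yes case.** Let $z$ be a solution of weight $|z|\le k$. Select its columns and $k-|z|$ bundles of the second kind. In each row $v$, the selected columns supply at most $k$ copies of $v$, and this number has the parity of $b_v$. So we can add bundles of the third kind until the selected bundles sum to $b$.

Move the groups of the selected bundles up by one position, using the singletons at the two ends, and leave all other groups in place. Then $\operatorname{len}_p=R\|b\|_1$ and $\operatorname{br}\le2\|b\|_1^2$. Hence
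$$\Delta_p(X,Y)\le4RMk+32w^pM^2k^2\le8RMk.$$

**No case.** Fix $g$. Call an item *costly* if it is broken or has $\ell(a)\ge w$.

Suppose that no costly item crosses $i$. Then the crossing items form entire groups, each mapped onto a group. None of these is a singleton, because a singleton mapped onto a singleton moves by $R\ge w$.

For a bundle $\tau$, let $z_\tau$ be the number of its groups in $I$ that cross $i$ upward, minus the number that cross downward. By (C), $\sum_\tau z_\tau\tau=b$. Reducing the row coordinates modulo $2$ shows that the coefficients of the column bundles solve $Az=y$. More than $Gk$ of them are therefore nonzero, and at least $MGk$ items cross $i$.

So every $i$ is crossed either by a costly item or by at least $MGk$ items. The quantity $\ell(a)^p+w^p\mathbf 1[a\text{ is broken}]$ is always at least $\ell(a)$, and it is at least $\ell(a)w^{p-1}$ if $a$ is costly. Distribute it evenly over the $\ell(a)$ values that $a$ crosses. This gives
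$$\operatorname{len}_p(g)+w^p\operatorname{br}(g)\ge R\min(w^{p-1},MGk)=RMGk,$$
and hence $\Delta_p(X,Y)\ge2RMGk$.

By (1), the gap in $d_{\mathrm{GW},p}$ is at least $(G/4)^{1/p}$. Since $G=n^{1/200}$ and $N=n^{O(p/(p-1))}$, this exceeds $N^{c(p-1)/p^2}$ for an absolute constant $c>0$. ∎

The reduction works for any gap $G\le n$. In particular, the separation between $p=1$ and $p>1$ already follows from the older decoding hardness $G=2^{\log^{1-\epsilon}n}$ of [4], under the assumption that NP has no quasi-polynomial time algorithms.
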